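\documentclass[prb,notitlepage,aps]{revtex4-1}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Molecules at The Brink:\\ Net Charge at The Threshold of Coulomb Explosion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a molecule cannot stay in one piece after losing more than a fixed number of electrons, however heavy its nuclei are. For the full $N$-electron Schr\"odinger operator with $M\ge2$ classical nuclei of comparable charges and total charge $Z$, stability implies $Z-N\le C$, with $C$ independent of $Z$. The best earlier bound grows almost like $Z^{5/7}$. Together with the recent bound for negative ions, whose atomic screening estimates we use, this shows that such molecules are neutral up to a constant. The main tool is a form bound for the multipole moments of an atomic core which is uniform in the nuclear charge.
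\end{abstract}

\maketitle

An atom survives the loss of any number of its electrons, but a molecule does not. Its nuclei are held together by the electrons alone, and when too few of these remain, it undergoes a Coulomb explosion. A molecule therefore has two binding--unbinding transitions. On the negative side an electron is expelled, and on the positive side the nuclei fly apart.

Hundertmark, Jex and Lange \cite{HJL} described how long--range repulsion between the fragments keeps an atom bound exactly at such a transition, see also \cite{Gri,BFLS}, and they singled out molecules as an open problem. For molecules one first has to know \emph{where} the transitions take place. Observed diatomic ions carry only a few units of charge, even if their nuclei are very heavy. Does the Schr\"odinger equation predict this?

We answer this question on the positive side. In atomic units, let
\begin{equation*}
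H=\sum_{j=1}^N\Big(-\frac12\Delta_j-\sum_{k=1}^M\frac{z_k}{|x_j-R_k|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}+\sum_{k<l}\frac{z_kz_l}{|R_k-R_l|}
\end{equation*}
act on $\bigwedge^NL^2(\R^3;\mathbb C^2)$, with $z_k\in\mathbb N$ and $Z=\sum_kz_k$. The energy of the molecule is the infimum of the spectrum of $H$ over all nuclear positions. The molecule is \emph{stable} if this infimum is attained and lies strictly below the total energy of any two parts into which its electrons and nuclei can be divided. Throughout, $M\ge2$ and $\Theta\ge1$ are fixed, and
\begin{equation}\label{eq:ratio}
\max_kz_k\le\Theta\min_kz_k\,.
\end{equation}
Our main result, Theorem \ref{thm:main} below, is that stability implies
\begin{equation*}
Z-N\le C(M,\Theta)\,.
\end{equation*}

On the negative side, Lieb \cite{Lie84} proved $N<2Z+M$, and the ionization conjecture $N\le Z+CM$ was recently established in a manuscript of OpenAI \cite{OA1}. On the positive side, the first limits on stability are due to Ruskai \cite{Rus}. Solovej \cite{Sol90}, for diatomic molecules, and Ruskai and Solovej \cite{RS} proved that stable molecules obeying \eqref{eq:ratio} satisfy
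\begin{equation}\label{eq:RS}
\frac{Z-N}{Z}\to0\quad\text{and}\quad Z^{1/3}\min_{k\ne l}|R_k-R_l|\to\infty\qquad\text{as }Z\to\infty\,.
\end{equation}
The best bound we know of in the literature is Ivrii's $Z-N\le CZ^{5/7-\delta}$, with a small $\delta>0$, again for comparable charges \cite{Ivr}. These asymptotic results rest on expansions of the total energy, whose errors grow with $Z$.

The intuition behind a uniform bound is simple. Near distance $r$ from a heavy nucleus, $z^{-1/3}\ll r\ll1$, there are about $r^{-3}$ electrons. They feel a potential $r^{-4}$ and carry an energy $r^{-7}$. If the net charge is large, the outermost electrons lie in this region. Thomas--Fermi theory should describe them, and in that theory molecules do not bind \cite{Tel,LS}.

This picture ignores the van der Waals attraction between the cores. Each core contains arbitrarily many fast electrons, whose charge fluctuations the slow outer electrons cannot screen. The estimates of \cite{OA1,OA2} bound averages of the field of a core, and they do not exclude that this attraction diverges with $Z$. We exclude it by exchanging a shell of electrons between two copies of the atom.

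\medskip\noindent
\textit{Thomas--Fermi model} We begin with the limiting problem, where the source of the repulsion is visible. For $\mu\ge0$ and $k_0=2^{3/2}/(3\pi^2)$, the equation
\begin{equation}\label{eq:TF}
\Delta\phi=4\pi k_0(\phi-\mu)_+^{3/2}\quad\text{on }\R^3\setminus\{0\}
\end{equation}
has exactly one solution $\phi_\mu$ which tends to zero at infinity and lies between two positive multiples of $|x|^{-4}$ near the origin \cite{BL,Ver,OA2}. It is radial and strictly decreasing. We have $\phi_0=\frac{81\pi^2}{8}|x|^{-4}$, and $\phi_1=q_*/|x|$ for $|x|\ge r_*$, with constants $q_*>0$ and $r_*\ge1$.

On $\dot H^1(\R^3)$ write $[v,v']=\frac1{4\pi}\int\nabla v\cdot\nabla v'$ and $[v]^2=[v,v]$. Thus $[v,v']$ is the Coulomb interaction of the charges which generate the potentials $v$ and $v'$. Given finitely many points $y_k$ at mutual distances at least $1$, and $0\le b\le1$, put
\begin{equation*}
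\Omega^b_k=\{x:|x-y_k|\le(1+b)|x-y_l|\text{ for all }l\}\,,\qquad
U_k(x)=\phi_\mu\big(\max\{|x-y_k|,\tfrac18\}\big)\,.
\end{equation*}
We will see that changing the potential of an atom from $U_k$ to $v_k$ costs at least $\frac12[v_k-U_k]^2$. The following form of Teller's theorem, modeled on the electrostatic inequality of Lieb and Yau \cite{LY}, says that the interaction cannot repay this cost.

\begin{theorem}\label{thm:TF}
Fix $\mu$, the points $y_k$, and $B>0$. If $v_k\in\dot H^1$ is harmonic outside $\Omega_k^b$ and $[v_k]\le B$, then, uniformly as $b\to0$,
\begin{equation*}
\frac12\sum_k[v_k-U_k]^2+\sum_{k<l}[v_k,v_l]\ge\frac1{8\pi}\sum_k\int_{\R^3\setminus\Omega_k^0}|\nabla U_k|^2-o(1)\,.
\end{equation*}
\end{theorem}

\begin{proof}
Let $U=\max_kU_k$ and $v=\sum_kv_k$. The function $U-U_k\ge0$ vanishes on $\Omega^0_k$ and at infinity. For $t>0$ the support of $(U-U_k-t)_+$ is therefore compact, and it is disjoint from $\Omega^b_k$ for small $b$. As $t\to0$ these functions converge to $U-U_k$ in $\dot H^1$. Hence $[v_k,U_k]=[v_k,U]+o(1)$, and the left side equals
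\begin{equation*}
\frac12[v]^2-\sum_k[v_k,U_k]+\frac12\sum_k[U_k]^2=\frac12[v-U]^2+\frac12\sum_k[U_k]^2-\frac12[U]^2+o(1)\,.
\end{equation*}
Since $U=U_k$ on $\Omega_k^0$, the claim follows.
\end{proof}

\noindent
\textit{Atoms} Consider one nucleus of charge $z\in\mathbb N$ at the origin. Let $H_{z,n}$ be the $n$-electron Hamiltonian and $E_z(n)$ the bottom of its spectrum. For a price $\lambda\ge0$ per electron put
\begin{equation*}
P_z(\lambda)=\min_{n\ge0}\big(E_z(n)+\lambda n\big)\,,\qquad K^\lambda=H_{z,n}+\lambda n-P_z(\lambda)\,,\qquad K=K^0\,.
\end{equation*}
These operators are nonnegative for every $n$. A \emph{state} is a pure or mixed state of finite kinetic energy with a fixed number $n\le M\Theta z$ of electrons. Expectations are written $\av{\cdot}$, or $\E$ when the electron positions are viewed as random variables, and $\|X\|_2=(\E X^2)^{1/2}$. Constants $C,c>0$ may depend on $M$ and $\Theta$, but never on $z$ or on the state.

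The charge distribution is $q=z\delta_0-\sum_j\delta_{x_j}$, and $q(g)=\int g\,dq$. We denote the electron density by $\rho$ and the mean potential by $\Phi=z/|x|-\rho*|x|^{-1}$. Fix a smooth, radially nonincreasing $\chi$ with $\chi=1$ for $|x|\le1$ and $\chi=0$ for $|x|\ge2$. Put
\begin{equation*}
\chi_u=\chi(\cdot/u)\,,\qquad S_u=q(\chi_u)\,,\qquad m(u)=\max\{u^{-3},1\}+\sqrt{u\av K}\,.
\end{equation*}
A \emph{shell of scale $u$} is a set $\cA=\{\alpha u\le|x|\le\alpha'u\}$, where constants may also depend on $\alpha,\alpha'$. We use the following results of \cite{OA1,OA2}, see Theorem 1.2 and Section 2 of \cite{OA2}.
\begin{enumerate}
\item[(A)] $E_z(z)\le P_z(0)+C$.
\item[(B)] If $s\to0$, $zs^3\to\infty$, and $n$ minimizes $E_z(n)+s^{-4}n$, then $s^3(z-n)\to q_*$.
\item[(C)] Let $\mathcal N$ be the number of electrons in a shell $\cA$ of scale $u$, and let $Y$ be their positions. For $y\in\cA$ let $J_y$ be the potential at $y$ of the nucleus and of the electrons with $|x_j-y|\ge4\cdot10^{-4}|y|$. In every state,
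\begin{equation*}
\|\mathcal N\|_2+u\,\big\|\big(\E[J_y|Y]\big)_+\big\|_2\le Cm(u)\,.
\end{equation*}
\end{enumerate}
In \cite{OA2}, (C) is stated for pure states and with conditioning on the finer data of a smooth localization. The form above follows by Jensen's inequality.

We localize not only in space, but also in collective variables. Let $F_1,\dots,F_p$ be symmetric Lipschitz functions of the positions, and let $\sigma_i>0$. Take $\zeta_0\in C_c^\infty(-1,1)$ with $\sum_{i\in\mathbb Z}\zeta_0(t-i)^2=1$, and put $G_\xi=\prod_i\zeta_0(F_i/\sigma_i-\xi_i)$ for $\xi\in\mathbb Z^p$. Then $\sum_\xi G_\xi^2=1$, each $F_i$ varies by at most $2\sigma_i$ on the support of $G_\xi$, and the IMS formula gives
\begin{equation}\label{eq:IMS}
\sum_\xi\av{G_\xi KG_\xi}-\av K=\frac12\E\sum_\xi|\nabla G_\xi|^2\le C\,\E\sum_i\sigma_i^{-2}|\nabla F_i|^2\,.
\end{equation}
We say that $F_i$ is localized with precision $\sigma_i$, and we call the normalized localized states \emph{components}.

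A sequence of charges $z$, lengths $r$ and states is \emph{admissible} if $r\to0$, $zr^3\to\infty$ and $r^7\av K$ is bounded. It is \emph{sharp} if, in addition, the variance of $r^3q(g(\cdot/r))$ tends to zero for $g=\chi$ and for every $g\in C_c(\R^3\setminus\{0\})$.

Admissible sequences can be \emph{sharpened}. Take $g_1=\chi$ and a sequence $g_2,g_3,\dots$ of smooth functions which is dense in $C_c(\R^3\setminus\{0\})$. Localize $r^3q(g_i(\cdot/r))$, $i\le p$, with precision $1/p$, where $p\to\infty$ slowly. By (C), the cost \eqref{eq:IMS} is $o(r^{-7})$, and every admissible sequence of components is sharp.

The first of our two atomic results says that deviations from the Thomas--Fermi potential cost their full field energy.

\begin{theorem}\label{thm:stiff}
(i) In every state, $\|S_u\|_2\le Cm(u)$ for $0<u\le1$.

(ii) Consider a sharp sequence with $\lambda r^4\to\mu<\infty$ and $r^7\av{K^\lambda}\to e<\infty$. Along a subsequence, locally on $\R^3\setminus\{0\}$, the density $r^6\rho(r\cdot)$ has a weak limit $\varrho$ in $L^{5/3}$, and $r^4\Phi(r\cdot)$ has a uniform limit $\phi$. Moreover $\phi=\phi_\mu+w$ with $w\in\dot H^1$ and $\frac12[w]^2\le e$.

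(iii) If a sequence is admissible, $\lambda=r^{-4}$ and $r^7\av{K^\lambda}\to0$, then $\|r^3S_{r_*r}-q_*\|_2\to0$.
\end{theorem}

The second result controls the multipole moments of the core as operators. The square root is essential, because the interaction of two cores is a sum of products of two such moments.

\begin{theorem}\label{thm:core}
There is a bounded function $\delta(\eps)$, tending to zero as $\eps\to0$, with the following property. Let $0<\eps\le\frac1{20}$, and let $r$ and $(zr^3)^{-1}$ be small enough, depending on $\eps$. If $f$ is real and harmonic on $\{|x|<3\eps r\}$, with $f(0)=0$ and $|\nabla f|\le1$, then for $n\le M\Theta z$
\begin{equation*}
\pm\sum_{j=1}^nf(x_j)\chi_{\eps r}(x_j)\le\delta(\eps)\,r^{3/2}\big(K+r^{-7}\big)^{1/2}\,.
\end{equation*}
\end{theorem}

Both theorems are proved in the supplementary material.

\medskip\noindent
\textit{General molecule} We cut the molecule into atoms and replace each core by a point charge. Two regimes remain. If the ions are far apart compared with their size, their net charges repel. If they touch or nearly touch, Theorem \ref{thm:TF} applies.

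\begin{theorem}\label{thm:main}
For $M\ge2$ and $\Theta\ge1$ there is a constant $C(M,\Theta)$ such that every stable molecule obeying \eqref{eq:ratio} satisfies $Z-N\le C(M,\Theta)$.
\end{theorem}

\begin{proof}
Suppose that $Q=Z-N\to\infty$ along a sequence of stable molecules. Put $R_{kl}=|R_k-R_l|$ and $R=\min_{k\ne l}R_{kl}$. All estimates are meant far enough along the sequence.

\emph{Step 1: The price.} Let $P=\sum_kP_{z_k}$. This function is concave and piecewise linear. Its slope is zero for large $\lambda$, and at least $Z$ near $\lambda=0$ by Zhislin's theorem \cite{Zhi}. Let $\lambda=s^{-4}$ maximize $P(\lambda)-\lambda N$. Then there are minimizers $n_k^\pm$ for $P_{z_k}(\lambda)$ with $\sum n_k^-\le N\le\sum n_k^+$.

By \eqref{eq:RS}, we may apply (B) at the two lengths $s'$ with $Mq_*s'^{-3}=2Q$ and $Mq_*s'^{-3}=Q/2$. Since minimizers decrease with the price, $s$ lies between these lengths. So (B) applies at $s$, and gives $s^3Q\to Mq_*$ and $N-\sum n_k^-=o(s^{-3})$. As $E_z(n)$ is nonincreasing in $n$, the energy of separated atoms satisfies, by (A),
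\begin{equation}\label{eq:sep}
E^{\rm sep}:=\min_{\sum n_k=N}\sum_kE_{z_k}(n_k)\le P(\lambda)-\lambda N+o(s^{-7})\le P(0)+Cs^{-7}\,.
\end{equation}
Put $r=\min\{R,s\}$. Then $r\to0$, and $z_kr^3\to\infty$ by \eqref{eq:RS}.

\emph{Step 2: Cells.} Fix $0<b\le1$ and let $d_R(x)=\min_k|x-R_k|$. Normalize the functions $(1+b-|x-R_k|/d_R(x))_+$ so that their squares sum to one. Their gradients are then bounded by $C/(b\,d_R)$ and vanish where $d_R<R/3$. We call the support of the $k$-th function the $k$-th cell. On it, $|x-R_l|\ge\max\{R_{kl}/3,|x-R_k|/2\}$ for $l\ne k$.

Apply the IMS formula to a ground state, whose energy is at most $E^{\rm sep}$. This gives a division of the electrons into $M$ groups, and a normalized $\psi$ which is antisymmetric in each group and has group $k$ in cell $k$, such that
\begin{equation}\label{eq:start}
\sum_k\av{H_k}+\av V-\av\cL\le E^{\rm sep}\,.
\end{equation}
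Here $H_k$ is the atomic Hamiltonian of nucleus $k$ and group $k$, with charge distribution $q_k$. Further, $V=\sum_{k<l}V(q_k,q_l)$ is the Coulomb interaction between the atoms. The localization error $\cL$ is the sum of $Cb^{-2}|x_j-R_k|^{-2}$ over all $k$ and all electrons of group $k$ with $|x_j-R_k|\ge R/3$.

The atomic estimates apply to the reduced state of each group. Put $\cK=r^{-7}+\sum_k\av{K_k}$, so that $m(u)\le C\sqrt{u\cK}$ for $u\ge r/20$. Summing (C) over dyadic shells gives
\begin{equation}\label{eq:L}
\av\cL\le Cb^{-2}r^2(r/R)^{3/2}\cK\,.
\end{equation}

\emph{Step 3: The cores.} For $\eps\le\eps_0=\frac1{20}$, let $q_k^\eps$ arise from $q_k$ by moving the fraction $\chi_{\eps r}(x_j-R_k)$ of each electron to $R_k$. Put $p_k^\eps=q_k-q_k^\eps$. By Theorem \ref{thm:core}, the potential of $p_k^\eps$ at a point $y$ of another cell lies between $\pm C\delta(\eps)r^{3/2}|y-R_k|^{-2}(K_k+r^{-7})^{1/2}$. By (C) and Theorem \ref{thm:stiff}(i),
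\begin{equation*}
\Big\|\int|y-R_k|^{-2}\,d|q_l^{\eps_0}|(y)\Big\|_2\le CR_{kl}^{-3/2}\cK^{1/2}\,.
\end{equation*}
Fixing the positions of group $l$ and using the Schwarz inequality, we get $|\av{V(p_k^\eps,q_l^{\eps_0})}|\le C\delta(\eps)(r/R_{kl})^{3/2}\cK$.

For two cores, expand $|R_k+x-R_l-y|^{-1}$ in products of homogeneous harmonic polynomials in $x$ and $y$. Terms with a constant factor do not contribute to $V(p_k^\eps,p_l^{\eps'})$. If the other factors are normalized to have Lipschitz constant $1$ on the ball of radius $3\eps_0r$, the absolute values of the coefficients sum to at most $CR_{kl}^{-3}$. Since $\pm A\le B$ and $\pm A'\le B'$ imply $\pm A\otimes A'\le B\otimes B'$, Theorem \ref{thm:core} gives $|\av{V(p_k^\eps,p_l^{\eps'})}|\le C\delta(\eps)\delta(\eps')(r/R_{kl})^3\cK$. Now
\begin{equation*}
V(q_k,q_l)-V(q_k^\eps,q_l^\eps)=V(p_k^\eps,q_l)+V(q_k,p_l^\eps)-V(p_k^\eps,p_l^\eps)\,.
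\end{equation*}
Inserting $q=q^{\eps_0}+p^{\eps_0}$ on the right, we find
\begin{equation}\label{eq:point}
\big|\av{V(q_k,q_l)-V(q_k^\eps,q_l^\eps)}\big|\le C\delta(\eps)(r/R_{kl})^{3/2}\cK\,.
\end{equation}

\emph{Step 4: An energy bound.} In $V(q_k^\eps,q_l^\eps)$, only terms containing one of the two central point charges can be negative. The charge at $R_k$ has $L^2$ norm at most $C(\eps^{-3}r^{-3}+\sqrt{\eps r\cK})$. The potential of $|q_l^\eps|$ at $R_k$ has $L^2$ norm at most $CR_{kl}^{-1/2}(\eps^{-3}r^{-7/2}+\sqrt\cK)$. Choosing one small $\eps$ and using \eqref{eq:point}, we obtain
\begin{equation}\label{eq:coer}
\av{V(q_k,q_l)}\ge-(r/R_{kl})^{1/2}\big(M^{-2}\cK+Cr^{-7}\big)\,.
\end{equation}
The bounds \eqref{eq:L}--\eqref{eq:coer} hold for every wave function supported in the cells. If such a function satisfies \eqref{eq:start} up to $o(r^{-7})$, then \eqref{eq:sep} gives
\begin{equation}\label{eq:main}
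\cK\le Cr^{-7}\,,\qquad\sum_k\av{K_k^\lambda}+\av V\le o(r^{-7})\,,
\end{equation}
with $C$ independent of $b$. In particular its reduced states form admissible sequences.

\emph{Step 5: Distant nuclei.} Suppose $R/s\to\infty$, so that $r=s$, and take $b=1$. By \eqref{eq:coer} and \eqref{eq:main}, $s^7\av{K_k^\lambda}\to0$ for every $k$. Write $q_k^{\eps_0}=q_k^{\rm in}-q_k^{\rm out}$, where $q_k^{\rm out}=\sum_j(1-\chi_{r_*s}(x_j-R_k))\delta_{x_j}$, summed over group $k$.

By Theorem \ref{thm:stiff}(iii), $q_k^{\rm in}$ has total charge $(q_*+o(1))s^{-3}$ in $L^2$. It is supported within $2r_*s$ of $R_k$, and its total variation is $O(s^{-3})$ in $L^2$. The net charge of the molecule is $Q=(Mq_*+o(1))s^{-3}$. Hence the positive measures $q_k^{\rm out}$ have masses $o(s^{-3})$ in $L^2$. Dropping their mutual repulsion and using \eqref{eq:point}, we get
\begin{equation*}
\av{V(q_k,q_l)}\ge(q_*^2-o(1))\,s^{-6}/R_{kl}\,.
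\end{equation*}
But $\av\cL=o(s^{-6}/R)$ by \eqref{eq:L}, and $\sum_k\av{H_k}\ge E^{\rm sep}$. This contradicts \eqref{eq:start}.

\emph{Step 6: Close nuclei.} We may now assume that $R/r$ is bounded, that $\lambda r^4\to\mu\in[0,1]$, and that each $(R_k-R_l)/r$ converges or tends to infinity. This divides the nuclei into clusters, at least one of which has two members. Let $y_k$ be the limiting rescaled positions within a cluster. These choices do not depend on $b$.

Sharpen $\psi$ for all atoms at once. Since $V-\cL$ is a multiplication operator, some component satisfies \eqref{eq:start} up to $o(r^{-7})$. It obeys \eqref{eq:main}, so its reduced states are sharp. Theorem \ref{thm:stiff}(ii) provides limits $\varrho_k$ and $w_k$, which we center at $y_k$, with
\begin{equation*}
\tfrac12[w_k]^2\le\lim r^7\av{K_k^\lambda}\le C\,.
\end{equation*}
The function $v_k=U_k+w_k$ is harmonic outside the cell $\Omega_k^b$ formed with the points of its cluster.

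Let $k\ne l$ lie in one cluster. By sharpness, the rescaled $q_k^\eps$ converge to a measure $\bar q_k^\eps$, which consists of $-(1-\chi_\eps(\cdot-y_k))\varrho_k$ and a point charge at $y_k$. The terms of $r^7\av{V(q_k^\eps,q_l^\eps)}$ containing a central point charge converge, because by (C) electrons beyond distance $tr$ contribute $O(t^{-1/2})$. The remaining term has a positive kernel, which we approximate from below by continuous kernels of compact support. Thus
\begin{equation*}
\liminf r^7\av{V(q_k^\eps,q_l^\eps)}\ge V(\bar q_k^\eps,\bar q_l^\eps)\,.
\end{equation*}
With $\tau_k=-\Delta w_k/4\pi$ and $\chi_\eps$ centered at $y_k$, the measure $\bar q_k^\eps$ is the sum of a radial part coming from $\phi_\mu$, the point charge $\tau_k(\chi_\eps)\delta_{y_k}$, and $(1-\chi_\eps)\tau_k$. Move the portion of the first two parts lying in $|x-y_k|<\frac18$ uniformly to the boundary sphere. By Newton's theorem the interaction is unchanged. The radial part becomes $-\Delta U_k/4\pi$. As $\eps\to0$, we have $\tau_k(\chi_\eps)\to0$, since $[\chi_\eps]\to0$. Also $\chi_\eps\tau_k\to0$ in $\dot H^{-1}$, by Hardy's inequality and density. Hence $V(\bar q_k^\eps,\bar q_l^\eps)\to[v_k,v_l]$, and \eqref{eq:point} gives
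\begin{equation*}
\liminf r^7\av{V(q_k,q_l)}\ge[v_k,v_l]\,.
\end{equation*}
For nuclei in different clusters this lower limit is nonnegative by \eqref{eq:coer}.

By \eqref{eq:main}, the left side in Theorem \ref{thm:TF}, summed over the clusters, is therefore at most zero. For small $b$ that theorem shows that it is positive. This contradiction completes the proof.
\end{proof}

In summary, the number of electrons which a molecule can lose without exploding stays bounded as its nuclei become heavy. A stable molecule binds its last electron strictly, so $N\le Z+CM$ by \cite{OA1}. Both of its binding--unbinding transitions therefore lie within a fixed distance of neutrality:
\begin{equation*}
|Z-N|\le C(M,\Theta)\,.
\end{equation*}
In particular, one universal constant bounds the net charge of all stable homonuclear diatomic molecules.

Our proof depends on the inputs (A)--(C), which at present are available as preprints. It uses compactness and gives no value for the constant. The restriction \eqref{eq:ratio} is the one in \cite{RS,Ivr}. To remove it one has to treat nuclei which are too light to be seen at the energy scale $r^{-7}$. Nuclei of finite mass, and the dependence of the constant on $M$, are not covered either.

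\newpage
\begin{center}
{\LARGE Supplementary material}
\end{center}

\noindent
\textit{Consequences of the screening bounds} Let $\cA$ be a shell of scale $u$, let $Y$ be as in (C), and let $\cA'$ be a shell in the interior of $\cA$. Let $\Lambda\ge1$, and let $0\le\omega\le1$ vanish on $\cA$ and equal $1$ for $|x|\le u/\Lambda$. We call $\Phi^\omega(y)=q(\omega|y-\cdot|^{-1})$ a \emph{far field}. Its conditional expectation $\Phi^\omega_Y=\E[\Phi^\omega|Y]$ is harmonic inside $\cA$.

On any smaller shell, $\Phi^\omega(y)$ differs from $J_y$, and its spherical mean differs from $S_u/|y|$, by at most
\begin{equation*}
C\sum_{|x_j|\ge u/(2\Lambda)}\frac1{\max\{u,|x_j|\}}\,.
\end{equation*}
By (C) this sum has $L^2$ norm at most $C\Lambda^3m(u)/u$. The mean value inequality, followed by Harnack's inequality and interior estimates, gives
\begin{align}
\big\|\sup_{\cA'}(\Phi_Y^\omega)_+\big\|_2&\le C\Lambda^3m(u)/u\,,\label{eq:far1}\\
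\big\|\sup_{\cA'}u^i|\nabla^i\Phi_Y^\omega|\big\|_2&\le C_i\big(\Lambda^3m(u)+\|S_u\|_2\big)/u\,,\qquad i\ge0\,.\label{eq:far2}
\end{align}
Similarly $\Phi(y)\le\E J_y\le Cm(u)/u$, while the spherical mean of $\Phi$ is $\av{S_u}/|y|+O(m(u)/u)$. Thus
\begin{equation}\label{eq:mean}
\av{S_u}\le Cm(u)\,,\qquad u^{-2}\int_{u<|x|<2u}|\Phi|\le C\big(m(u)+\av{S_u}_-\big)\,.
\end{equation}

Next let $a^2+\tilde a^2=1$ be a smooth partition of unity at scale $u$, with $a$ supported in $\cA'$. Remove the electrons localized by $a$, in the sense of \cite{Lew}. The result is a mixture of fermionic states supported where $\tilde a\ne0$. If $\gamma$ is the original one-body density matrix, the energy changes by
\begin{equation}\label{eq:remove}
\frac12\int\rho\,(|\nabla a|^2+|\nabla\tilde a|^2)-\mathrm{Tr}\big({-\tfrac12}\Delta\,a\gamma a\big)
-\E\sum_{i\ne j}\frac{a(x_i)^2\,(1-\frac12a^2-\omega)(x_j)}{|x_i-x_j|}+\E\sum_ia(x_i)^2\Phi_Y^\omega(x_i)\,.
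\end{equation}
The kernel of the third term is nonnegative. By (C) and \eqref{eq:far1}, the first and last terms are at most $Cm(u)^2/u$. The whole expression is at least $-\av K$. With the Lieb--Thirring inequality it follows that, for every shell $\cA$ of scale $u\le1$,
\begin{equation}\label{eq:local}
T_\cA+\E\sum_{i\ne j,\ x_i,x_j\in\cA}\frac1{|x_i-x_j|}+\int_\cA\rho^{5/3}\le C\big(u^{-7}+\av K\big)\,,
\end{equation}
where $T_\cA$ is the kinetic energy in $\cA$.

\medskip\noindent
\textit{Comparison with Thomas--Fermi theory} The replacement of electrons in a conditional field follows \cite{OA1}. The induction over length scales goes back to Solovej \cite{Sol03}.

\begin{lemma}\label{lem:replace}
In the setting of Theorem \ref{thm:stiff}(ii), assume also $\av{S_r}\ge-Cr^{-3}$. Then its conclusion holds with $\phi_\mu$ replaced by some solution $\phi^*$ of \eqref{eq:TF} which tends to zero at infinity.
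\end{lemma}

\begin{proof}
By (C), \eqref{eq:mean} and \eqref{eq:local}, the rescaled densities are locally bounded in $L^{5/3}$ and the rescaled potentials in $L^1$. The potentials are then locally bounded in $W^{2,5/3}$. This gives the limits, with $\Delta\phi=4\pi\varrho$. The same bounds show that the average of $|\phi|$ over $t<|x|<2t$ is $O(t^{-1/2})$ as $t\to\infty$.

We work in rescaled variables and write $D(g)=\frac12\iint g(x)g(y)|x-y|^{-1}$ and $c_{\rm TF}=\frac3{10}(3\pi^2)^{2/3}$. Take a shell $\cA$, a cutoff $a$ equal to $1$ on $\cA$, and $0\le\sigma\in C_c^\infty$ supported in the interior of $\cA$. Remove the electrons localized by $a$, using \eqref{eq:remove} with a smooth $\omega$ equal to $1$ near zero and infinity. Then insert a quasi-free state of density $\sigma+o(1)$, built from coherent states of rescaled width $r^{1/2}$. Its support is disjoint from that of the remaining electrons.

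We bound the change of energy, multiplied by $r^7$, from above. The first term of \eqref{eq:remove} tends to zero. By the coherent state bounds \cite{Lie81}, the removed kinetic energy is at least $c_{\rm TF}\int(a^2\varrho)^{5/3}-o(1)$. The inserted kinetic energy is $c_{\rm TF}\int\sigma^{5/3}+o(1)$, and the inserted repulsion is at most $D(\sigma)+o(1)$.

By sharpness and (C), on each shell the empirical measure $r^3\sum_j\delta_{x_j/r}$ converges to $\varrho$ in mean square in the dual norm of $C^1$. Truncating the kernel shows that the pair sum in \eqref{eq:remove} is asymptotically at least its value for $\varrho\otimes\varrho$. Also $r^3\|S_r\|_2$ is bounded, so \eqref{eq:far2} allows us to replace the empirical measure by $\varrho$ in the last term. Since $K^\lambda\ge0$ in the new state, we obtain
\begin{equation*}
0\le e+c_{\rm TF}\int\big(\sigma^{5/3}-(a^2\varrho)^{5/3}\big)-\int(\phi-\mu)(\sigma-a^2\varrho)+D(\sigma-a^2\varrho)\,.
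\end{equation*}

By approximation we may take $a^2=1_\cA$, and let $\sigma$ minimize the right side among nonnegative functions in $L^{5/3}(\cA)$. At $\sigma=1_\cA\varrho$ the right side equals $e$. It is the sum of a convex functional and the quadratic term $D$, so the minimizer satisfies $D(\sigma-1_\cA\varrho)\le e$. Thus $w_\cA=(\sigma-1_\cA\varrho)*|x|^{-1}$ obeys $\frac12[w_\cA]^2\le e$. The Euler--Lagrange equation says that $\phi-w_\cA$ solves \eqref{eq:TF} inside $\cA$.

Let $\cA$ increase to $\R^3\setminus\{0\}$, and take a weak limit $w$ of $w_\cA$ in $\dot H^1$. By local compactness in $L^2$, $\phi^*=\phi-w$ solves \eqref{eq:TF}. The function $|\phi^*|$ is subharmonic and its averages over large shells tend to zero. Hence $\phi^*\to0$ at infinity.
\end{proof}

To identify $\phi^*$, define
\begin{equation*}
d(u)=\int_{1<|x|<2}|u^4\Phi(ux)-\phi_0(x)|\,dx\,.
\end{equation*}
We fix $\eta_0>0$ so small that two statements hold. First, in Lemma \ref{lem:replace},
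\begin{equation}\label{eq:ident}
\limsup_{t\to0}\int_{1<|x|<2}|t^4\phi(tx)-\phi_0(x)|\,dx\le\eta_0\quad\Longrightarrow\quad\phi^*=\phi_\mu\,.
\end{equation}
Indeed, $w\in L^6$ contributes $O(t^{7/2})$ to this integral. The functions $t^4\phi^*(t\cdot)$ are bounded in $C^1$ on the shell by a universal constant, by subharmonicity and \eqref{eq:TF}. For small $\eta_0$ they therefore lie between $\phi_0/2$ and $2\phi_0$, and uniqueness applies.

Second, $\av{S_u}=-\frac1{4\pi}\int\Phi\Delta\chi_u=u^{-3}(c_1+O(d(u)))$ with $c_1=\frac1{4\pi}\int\nabla\phi_0\cdot\nabla\chi>0$. So we can arrange that
\begin{equation}\label{eq:pos}
d(u)\le2\eta_0\ \Longrightarrow\ \av{S_u}\ge0\,,\qquad
d(u),d(2u)\le2\eta_0\ \Longrightarrow\ \int_{u<|x|<4u}\rho\ge\av{S_u-S_{2u}}\ge cu^{-3}\,.
\end{equation}
Finally, choose $C_0$ by Sobolev's inequality so that $(\int_{1<|x|<2}|w|)^2\le\frac12C_0[w]^2$.

\begin{lemma}\label{lem:som}
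For $0<\eta\le\eta_0$ there is $T=T(\eta)\ge1$ such that every state satisfies
\begin{equation}\label{eq:som}
d(u)\le\eta+C_0\eta^{-1}u^7\av K\qquad\text{for }Tz^{-1/3}\le u\le1/T\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho^{\rm TF}$ and $\Phi^{\rm TF}$ belong to the neutral Thomas--Fermi atom. The Lieb--Oxford inequality and the leading semiclassical asymptotics give the standard bound $D(\rho-\rho^{\rm TF})\le\av K+o(z^{7/3})$, uniformly in the state \cite{Lie81}. By the Sommerfeld asymptotics \cite{LS} there is $T_0$ such that $d(u)$, computed with $\Phi^{\rm TF}$, is at most $\eta/4$ for $u\ge T_0z^{-1/3}$. For such $u$,
\begin{equation}\label{eq:base}
d(u)\le\eta/4+\big(C_0u^7\av K+o(u^7z^{7/3})\big)^{1/2}\,.
\end{equation}
Call $u\ge T_0z^{-1/3}$ bad if the inequality in \eqref{eq:som} fails for some state. If the lemma is false, there are charges $z\to\infty$ with bad lengths $r\to0$. We take $r$ less than twice the infimum of the bad lengths. By \eqref{eq:base}, $zr^3\to\infty$.

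For an arbitrary state put $u=\min\{r/2,(\eta^2/(C_0\av K))^{1/7}\}$. If $u\ge T_0z^{-1/3}$, then $d(u)\le2\eta$ and $\av{S_u}\ge0$. Otherwise $S_u\ge-M\Theta z\ge-Cu^{-3}$. Counting the electrons between $u$ and $2r$ by (C) gives, with constants depending on $\eta$,
\begin{equation}\label{eq:low}
\av{S_r}\ge-C\big(u^{-3}+\sqrt{r\av K}\big)\ge-Cm(r)\,.
\end{equation}
By \eqref{eq:mean}, $d(r)\le C(1+\sqrt e)$ in every state, where $e=r^7\av K$.

The violating states therefore form an admissible sequence. Sharpen it. Since $d(r)$ is convex in the density, some component satisfies $d(r)\ge\eta+C_0e/\eta-o(1)$. Its $e$ is again bounded, and we may assume that it converges. Apply Lemma \ref{lem:replace} with $\lambda=0$. No length $tr$ with fixed $t\le\frac12$ is bad, so \eqref{eq:ident} gives $\phi=\phi_0+w$. Then $\lim d(r)\le\sqrt{C_0e}\le\frac12(\eta+C_0e/\eta)$, a contradiction.
\end{proof}

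\begin{proof}[Proof of Theorem \ref{thm:stiff}]
(i) Repeat the argument for \eqref{eq:low} with $\eta=\eta_0$, starting from the length $\min\{u,1/T,(\eta_0^2/(C_0\av K))^{1/7}\}$. With \eqref{eq:mean} this gives $|\av{S_u}|\le Cm(u)$ in every state. Localize $S_u$ with precision $u^{-3}$, at cost $Cu^4m(u)$. Apply the bound on the mean to each component, square, and average.

(ii) By (i), Lemma \ref{lem:replace} applies. Lemma \ref{lem:som} and \eqref{eq:ident} give $\phi^*=\phi_\mu$.

(iii) Sharpen the sequence. The numbers $r^7\av{K^\lambda}$ of the components are nonnegative, and their average tends to zero. Hence, apart from components of total weight $o(1)$, they tend to zero uniformly. Since the electron number is fixed, $r^7(K-K^\lambda)$ is a bounded constant. So every sequence of such components is sharp. By (ii) it satisfies $r^3S_{r_*r}\to-\frac1{4\pi}\int\phi_1\Delta\chi_{r_*}=q_*$ in $L^2$. For each remaining component, (i) bounds $\E(r^3S_{r_*r}-q_*)^2$ by $C(1+r^7\av{K^\lambda})$. Their weighted sum is $o(1)$.
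\end{proof}

\noindent
\textit{Exchange of a shell} Let $f$ be harmonic on $\{|x|<3u\}$ with $f(0)=0$ and $|\nabla f|\le1$, and put $A_u=\sum_jf(x_j)\chi_u(x_j)$. Then $\av{A_u}=\frac1{4\pi}\int\Phi\,\Delta(f\chi_u)$. The function $\Delta(f\chi_u)$ is supported in $u\le|x|\le2u$, is $O(1/u)$, and has zero spherical means. By \eqref{eq:mean} and Theorem \ref{thm:stiff}(i), for $u\le1$,
\begin{equation}\label{eq:Amean}
|\av{A_u}|\le Cu^{3/2}\big(u^{-7}+\av K\big)^{1/2}\qquad\text{and}\qquad|\av{A_u}|\le Cu^{-2}d(u)\,.
\end{equation}
At energy $\kappa=u^{-7}$ this allows moments of size $\kappa^{2/7}$, whereas Theorem \ref{thm:core} requires an exponent below $\frac14$. We reach such an exponent by comparing two states whose electrons look alike in one intermediate shell. If their cores produced different fields there, this shell could not be in equilibrium with both cores.

\begin{lemma}\label{lem:swap}
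Let $\kappa$ be large and $\kappa^{-1/6}\le u\le1$. There is a partition $G_\xi$ as in \eqref{eq:IMS} with
\begin{equation}\label{eq:cost}
\E\sum_\xi|\nabla G_\xi|^2\le C\kappa^{0.72}\big(1+\av K/\kappa\big)
\end{equation}
in every state, and with the following property. If two pure states are supported in the support of the same $G_\xi$ and $\av K_1,\av K_2\le\kappa^{8/7}$, then
\begin{equation*}
|\av{A_u}_1-\av{A_u}_2|\le C\kappa^{0.249}\big(1+(\av K_1+\av K_2)/\kappa\big)\,.
\end{equation*}
\end{lemma}

\begin{proof}
Put $\ell=\kappa^{-20/119}\le u$ and $\tau=\kappa\ell^7=\ell^{21/20}$. If $\ell<T(\eta_0)z^{-1/3}$, there are at most $C\ell^{-3}$ electrons, and it suffices to localize $A_u$ with precision $1$. So assume the opposite.

\emph{The partition.} Let $\Lambda=\kappa^\alpha$, with a small $\alpha>0$ chosen at the end. We write $X\lesssim X'$ for $X\le C\Lambda^{C_1}X'$ with an absolute exponent $C_1$. We use the variable $y=x/\ell$ and multiply energies by $\ell^7$. Put
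\begin{equation*}
\omega=1-\chi_\Lambda+\chi_{1/\Lambda}\,,\qquad\nu=\ell^3\sum_j\delta_{y_j}\,,\qquad\nu^\circ=(1-\omega)\nu\,.
\end{equation*}
Localize $A_u-A_{\ell/\Lambda}$ with precision $1$. For all $p\in(2\Lambda)^{-1}\mathbb Z^3$ with $|p|\le1/\tau$, localize the real and imaginary parts of $\int e^{ip\cdot y}d\nu^\circ$ with precision $\tau(1+|p|)$. By (C), the cost is
\begin{equation}\label{eq:cost2}
\lesssim\ell^{-3}+\av K^{1/2}+\tau^{-5}\ell^4m(\ell)\lesssim\kappa^{5/7}\big(1+\av K/\kappa\big)\,.
\end{equation}

Let $\nu_1,\nu_2$ be the measures $\nu$ of independent configurations drawn from the two states. Put $\varsigma=\nu_1-\nu_2$, $\varsigma^\circ=(1-\omega)\varsigma$ and $e=\ell^7(\av K_1+\av K_2)$. Then $e\to0$ as $\kappa\to\infty$. The mass of $\nu_i^\circ$ has mean $\lesssim1$ and is localized, so it is $\lesssim1$ almost surely. Hence $|\int e^{ip\cdot y}d\varsigma^\circ|\lesssim\min\{1,\tau(1+|p|)\}$ for all lattice points $p$. Expanding in Fourier series, we get almost surely
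\begin{equation}\label{eq:close}
\Big|\int g\,d\varsigma^\circ\Big|\lesssim\tau\|g\|_{C^5}\quad\text{for all }g\,,\qquad\sum_p(1+|p|)^{-4}\Big|\int e^{ip\cdot y}d\varsigma^\circ\Big|^2\lesssim\tau\,.
\end{equation}
The first bound also holds for $\nu_1^\circ-\E\nu_1^\circ$.

The function $h=(\omega\varsigma)*|y|^{-1}$ is the difference of the two rescaled far fields. Let $Y$ record the electrons of both configurations in $\frac1{16}\le|y|\le16$. By \eqref{eq:far2} and Theorem \ref{thm:stiff}(i), the conditional expectation of either far field has $C^6$ norm $\lesssim1$ on $\frac18\le|y|\le8$, in mean square.

\emph{The exchange.} Give each electron a color in $\mathbb C^2$, with Pauli matrices $\sigma^x,\sigma^y,\sigma^z$. Let only equal colors repel, through $\frac12(1+\sigma_i^z\sigma_j^z)|x_i-x_j|^{-1}$. This fermionic system consists of two independent atoms, so its energy is at least $2P_z(0)$. Put the first state in one color and the second in the other. Then apply $e^{i\theta(y)\sigma^y}$ to every electron, in the spirit of the twist of Lieb, Schultz and Mattis \cite{LSM}. Here $0\le\theta\le\frac\pi2$ is smooth, equals $\frac\pi2$ for $\frac14\le|y|\le6$, and is supported in $\frac18<|y|<8$.

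In the energy of the twisted state, $\sigma^z$ is replaced by $\cos2\theta\,\sigma^z\pm\sin2\theta\,\sigma^x$. Terms which change the number of electrons of a color have zero expectation. The kinetic energy thus increases by $O(\ell^2)$. With $t=\sin2\theta\ge0$, the $\sigma^x\sigma^x$ term is a negative multiple of
\begin{equation*}
\int\mathrm{Tr}\big(\gamma_1\,te^{ip\cdot y}\,\gamma_2\,te^{-ip\cdot y}\big)\,\frac{dp}{|p|^2}\ge0\,,
\end{equation*}
so it can be dropped from an upper bound. The remaining change of energy is
\begin{equation*}
-\frac14\E\iint_{y\ne y'}\frac{1-\cos2\theta(y)\cos2\theta(y')}{|y-y'|}\,d\varsigma\,d\varsigma
=-\frac14\E\iint_{y\ne y'}\frac{t(y)t(y')}{|y-y'|}\,d\varsigma\,d\varsigma-\frac12I\,,
\end{equation*}
where
\begin{equation*}
I=\E\iint\frac{\sin^2(\theta(y)-\theta(y'))}{|y-y'|}\,d\varsigma\,d\varsigma\,.
\end{equation*}
In the integral containing $t$, split $|y|^{-1}$ into the Yukawa potential of range $\ell^{5/4}$ and a positive definite remainder. The remainder contributes at least $-C\ell^{3-5/4}$, which comes from the missing diagonal. In the Yukawa part only pairs from different configurations are negative. By independence, Young's inequality and \eqref{eq:local}, they contribute at least $-C(\ell^{5/4})^{7/5}$. As the total change of energy is at least $-e$,
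\begin{equation}\label{eq:I}
I\le2e+C\ell^{7/4}\le2e+C\tau\,.
\end{equation}

On the other hand $|I|\lesssim\tau$. To see this, write $\varsigma=\varsigma^\circ+\omega\varsigma$. The term with $\omega\varsigma$ twice vanishes. The mixed term is $2\E\int\sin^2\theta\,\E[h|Y]\,d\varsigma^\circ$, which is $\lesssim\tau$ in modulus by \eqref{eq:close}. Finally, the kernel is a sum of smooth functions of $(y,y')$ times $(y-y')_i(y-y')_j/|y-y'|$. Cut off smoothly for $|y-y'|>4\Lambda$, the latter factor has Fourier coefficients $\lesssim(1+|p|)^{-4}$. So the second bound in \eqref{eq:close} controls the term with $\varsigma^\circ$ twice.

\emph{A displacement.} Let $v$ be a vector field supported in $\frac12<|y|<5$ with $\|v\|_{C^5}\le1$. Transform the first state unitarily by $y\mapsto y+\epsilon v(y)$, and let $e_1(\epsilon)\ge0$ be the resulting value of $\ell^7\av K_1$. We claim that
\begin{equation*}
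e_1(\epsilon)+e_1(-\epsilon)-2e_1(0)\lesssim\epsilon^2\,.
\end{equation*}
For the kinetic energy, and for pairs within $\frac14\le|y|\le6$, this follows from (C) and \eqref{eq:local}. Here the second derivative of a pair term in $\epsilon$ is at most $C|y_i-y_j|^{-1}$. For the interaction with the rest of $\nu_1^\circ$ it follows from the mass bound. For the far field it follows by conditioning on $Y$. Consequently $e_1(\epsilon)\lesssim e+\epsilon^2$.

The displacement changes nothing where $t\ne0$. So \eqref{eq:I} applies to the displaced first state and the second state, and gives $I(\epsilon)\lesssim e+\tau+\epsilon^2$. The kernel of $I$ vanishes when both points lie where $\theta=\frac\pi2$. Therefore
\begin{equation*}
I(\epsilon)-I(0)=2\E\int\big(W(y+\epsilon v)-W(y)\big)\,d\nu_1^\circ\,,\qquad W=(\cos^2\theta\,\varsigma^\circ)*|y|^{-1}+h\,.
\end{equation*}
By \eqref{eq:close}, the first part of $W$ is $\lesssim\tau$ in modulus on $\frac12\le|y|\le5$. In the second part, condition on $Y$ and replace $\nu_1^\circ$ by its mean, at an error $\lesssim\tau$. Let $\varrho_1$ be the density of this mean, and let $\bar h=\E h$. Taylor's formula gives $|I(\epsilon)-2\epsilon\int\varrho_1v\cdot\nabla\bar h|\lesssim\tau+\epsilon^2$. Taking $\epsilon=\pm\sqrt\tau$, we conclude that
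\begin{equation}\label{eq:force}
\Big|\int\varrho_1\,v\cdot\nabla\bar h\Big|\lesssim\sqrt\tau\,(1+e/\tau)\,.
\end{equation}

\emph{Multipoles.} Write $\bar h=h^{\rm in}+h^{\rm out}$, where the sources of $h^{\rm in}$ lie in $|y|\le2/\Lambda$ and those of $h^{\rm out}$ in $|y|\ge\Lambda$. By \eqref{eq:far2} at scale $\ell/\Lambda$, we have $|h^{\rm in}|\lesssim1$ on $|y|=4/\Lambda$. By (C), $|h^{\rm out}|\lesssim1$ on $|y|=\Lambda/2$. Fix an integer $L$, depending only on $\alpha$, with $\Lambda^{-L}\le\tau$. Truncate both multipole expansions at degree $L$, and call the sum $h_L$. Both errors are $\lesssim\tau$ in $C^1$ on $\frac12\le|y|\le5$. From now on $C$, but not $C_1$, may depend on $L$.

On $1\le|y|\le4$ the density $\varrho_1$ has mass at least $c$, by \eqref{eq:pos} and Lemma \ref{lem:som}. It has $L^{5/3}$ norm at most $C$, by \eqref{eq:local}. Such densities form a weakly compact set. The field $\nabla h_L$ belongs to a fixed finite-dimensional space of real analytic fields, whose nonzero elements vanish only on null sets. Let $\zeta\ge0$ be a cutoff supported in $\frac12<|y|<5$ and equal to $1$ on $1\le|y|\le4$. By compactness,
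\begin{equation*}
\int\varrho_1\zeta|\nabla h_L|^2\ge c\,\|\zeta\nabla h_L\|_{C^5}^2\,.
\end{equation*}
Use \eqref{eq:force} with $v$ proportional to $\zeta\nabla h_L$. It bounds every coefficient of $h_L$ except the constant one, and so $|h^{\rm in}|\lesssim\sqrt\tau(1+e/\tau)$ on $1\le|y|\le2$. Hence
\begin{equation*}
|\av{A_{\ell/\Lambda}}_1-\av{A_{\ell/\Lambda}}_2|=\frac{\ell^{-3}}{4\pi}\Big|\int h^{\rm in}\,\Delta\big(\chi f(\ell\cdot)\big)\Big|\lesssim\ell^{-2}\sqrt\tau\,(1+e/\tau)\,.
\end{equation*}
Here $\ell^{-2}\sqrt\tau=\kappa^{59/238}$ with $59/238<0.248$, and $e/\tau=(\av K_1+\av K_2)/\kappa$. The means of $A_u-A_{\ell/\Lambda}$ differ by at most $2$. Choose $\alpha$ so that $\Lambda^{C_1}\le\kappa^{0.001}$. Together with \eqref{eq:cost2}, this proves the lemma.
\end{proof}

\noindent
\textit{Form bound for the core} It remains to turn Lemma \ref{lem:swap} into an estimate for transitions between different energies.

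\begin{proof}[Proof of Theorem \ref{thm:core}]
Put $u_0=\eps r$. We first claim that, in every state,
\begin{equation}\label{eq:A0}
|\av{A_{u_0}}|\le Cu_0^{3/2}\big(r^{-7}+\av K\big)^{1/2}\,.
\end{equation}
Let $X=u_0^{7/2}(r^{-7}+\av K)^{1/2}\ge\eps^{7/2}$. If $X\ge\eta_0$, use the first bound in \eqref{eq:Amean}. Otherwise use the second, and Lemma \ref{lem:som} with $\eta=2^{-i}\eta_0\in[X,2X]$. For fixed $\eps$ only finitely many $\eta$ occur, so that lemma applies when $r$ and $(zr^3)^{-1}$ are small.

Let $\Pi_j$ be the spectral projection of $K+r^{-7}$ onto $[\kappa_j,2\kappa_j)$, where $\kappa_j=2^jr^{-7}$ and $j\ge0$. Fix $j\le k$ and put
\begin{equation*}
\kappa=\kappa_k\,,\quad t=2^{k-j}\le\kappa\,,\quad\beta=\tfrac1{28}+\tfrac1{1000}\,,\quad g=\kappa^{2/7}t^{-\beta}\,,\quad\Gamma=t^{7\beta/4}\,,\quad u=\min\{u_0,g^{-1/2}\}\,.
\end{equation*}
Then $g\ge\kappa^{0.249}$. For small $r$ we also have $u\ge\kappa^{-1/6}$ and $2\Gamma^2\kappa\le\kappa^{8/7}$. By (C),
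\begin{equation}\label{eq:outer}
\|(A_{u_0}-A_u)\Pi_j\|\le C\big(g+u_0^{3/2}\kappa_j^{1/2}\big)\,.
\end{equation}
If $u<u_0$, then $u^{-7}\le\kappa$ and we use \eqref{eq:Amean}. If $u=u_0$, we use \eqref{eq:A0}. In both cases every state satisfies
\begin{equation}\label{eq:Au}
|\av{A_u}|\le Cu^{3/2}(\kappa+\av K)^{1/2}\le Cg\Gamma\big(1+\av K/\kappa\big)^{1/2}\,.
\end{equation}

Take the partition from Lemma \ref{lem:swap}. Let $e_\xi$ be the infimum of $\av K$ over pure states supported in the support of $G_\xi$. If $e_\xi\le\Gamma^2\kappa$, choose such a state with $\av K\le e_\xi+\kappa$, and let $c_\xi$ be its value of $\av{A_u}$. Otherwise put $c_\xi=0$. By \eqref{eq:Au}, $|c_\xi|\le Cg\Gamma^2$. Every pure state supported in the support of $G_\xi$ satisfies
\begin{equation*}
|\av{A_u}-c_\xi|\le Cg\big(1+\av K/\kappa\big)\,.
\end{equation*}
For $\av K\le\Gamma^2\kappa$ this is Lemma \ref{lem:swap}. For larger $\av K$ each of the two terms obeys the bound separately.

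Let $F=\sum_\xi c_\xi G_\xi^2$. Summing over components with \eqref{eq:IMS} and \eqref{eq:cost} gives $|\av{A_u-F}|\le Cg(1+\av K/\kappa)$ in every state. Hence $\|\Pi_k(A_u-F)\Pi_j\|\le Cg$. For a unit vector $\psi$ in the range of $\Pi_j$,
\begin{equation*}
\kappa\|\Pi_kF\psi\|^2\le\av{F\psi,(K+r^{-7})F\psi}
=\mathrm{Re}\av{F^2\psi,(K+r^{-7})\psi}+\tfrac12\E|\nabla F|^2\le Cg^2\Gamma^4\big(\kappa_j+\kappa^{0.72}\big)\,.
\end{equation*}
Since $\Gamma^4=t^{0.257}\le\min\{t,\kappa^{0.28}\}$, this gives $\|\Pi_kF\Pi_j\|\le Cg$. With \eqref{eq:outer} we obtain
\begin{equation*}
\|\Pi_kA_{u_0}\Pi_j\|\le C\big(g+u_0^{3/2}\kappa_j^{1/2}\big)\,.
\end{equation*}
By \eqref{eq:A0}, this norm is also at most $Cu_0^{3/2}\kappa_k^{1/2}$. Together,
\begin{equation*}
\frac{\|\Pi_kA_{u_0}\Pi_j\|}{r^{3/2}(\kappa_j\kappa_k)^{1/4}}\le C\eps^{3/2}2^{-(k-j)/4}+C\min\Big\{\eps^{3/2}2^{(k-j)/4},\ 2^{-3j/14}\,2^{-(k-j)/1000}\Big\}\,.
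\end{equation*}
Extend the right side to a symmetric matrix in $j,k\ge0$, and let $\delta(\eps)$ be its norm on $\ell^2$. The first term contributes $O(\eps^{3/2})$ by Schur's test. The sum of all entries of the second term is bounded, and it tends to zero with $\eps$ by dominated convergence. Finally,
\begin{equation*}
|\av{\psi,A_{u_0}\psi}|\le\delta(\eps)\,r^{3/2}\sum_j\kappa_j^{1/2}\|\Pi_j\psi\|^2\le\delta(\eps)\,r^{3/2}\av{\psi,(K+r^{-7})^{1/2}\psi}\,.\qedhere
\end{equation*}
\end{proof}

\begin{thebibliography}{99}
\bibitem{HJL} D.~Hundertmark, M.~Jex and M.~Lange, \emph{Quantum systems at the brink: Properties of atomic bound states at the ionization threshold}, arXiv:2012.12748.
\bibitem{Gri} D.~K.~Gridnev, J. Math. Phys. \textbf{53}, 102108 (2012).
\bibitem{BFLS} J.~Bellazzini, R.~L.~Frank, E.~H.~Lieb and R.~Seiringer, Rev. Math. Phys. \textbf{26}, 1350021 (2014).
\bibitem{Lie84} E.~H.~Lieb, Phys. Rev. A \textbf{29}, 3018 (1984).
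\bibitem{OA1} OpenAI, \emph{Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms}, preprint, 24 September 2026, github.com/openai/math.
\bibitem{Rus} M.~B.~Ruskai, Lett. Math. Phys. \textbf{18}, 121 (1989).
\bibitem{Sol90} J.~P.~Solovej, Commun. Math. Phys. \textbf{130}, 185 (1990).
\bibitem{RS} M.~B.~Ruskai and J.~P.~Solovej, \emph{Asymptotic neutrality of polyatomic molecules}, in Lecture Notes in Physics \textbf{403} (Springer, 1992), p.~153.
\bibitem{Ivr} V.~Ivrii, \emph{Asymptotics of the ground state energy of heavy molecules and related topics}, arXiv:1210.1132, Section 6.3.
\bibitem{Tel} E.~Teller, Rev. Mod. Phys. \textbf{34}, 627 (1962).
\bibitem{LS} E.~H.~Lieb and B.~Simon, Adv. Math. \textbf{23}, 22 (1977).
\bibitem{OA2} OpenAI, \emph{Generalized ionization energies for full Coulomb atoms}, preprint, 24 September 2026, github.com/openai/math.
\bibitem{BL} H.~Brezis and E.~H.~Lieb, Commun. Math. Phys. \textbf{65}, 231 (1979).
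\bibitem{Ver} L.~V\'eron, Nonlinear Anal. \textbf{5}, 225 (1981).
\bibitem{LY} E.~H.~Lieb and H.-T.~Yau, Commun. Math. Phys. \textbf{118}, 177 (1988).
\bibitem{Zhi} G.~M.~Zhislin, Trudy Moskov. Mat. Obshch. \textbf{9}, 81 (1960).
\bibitem{Lew} M.~Lewin, J. Funct. Anal. \textbf{260}, 3535 (2011).
\bibitem{Sol03} J.~P.~Solovej, Ann. of Math. \textbf{158}, 509 (2003).
\bibitem{Lie81} E.~H.~Lieb, Rev. Mod. Phys. \textbf{53}, 603 (1981).
\bibitem{LSM} E.~Lieb, T.~Schultz and D.~Mattis, Ann. Phys. \textbf{16}, 407 (1961).
\end{thebibliography}

\end{document}
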